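\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cH{\mathcal H}\def\cT{\mathcal T}\def\cS{\mathcal S}
\def\GC{\Gamma^{\C}}\def\ov{\overline}\def\wt{\widetilde}
\def\la{\langle}\def\ra{\rangle}\def\eps{\varepsilon}\def\phi{\varphi}
\def\hf{\tfrac12}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The spectrum of the closed $\mathrm{SL}(2,\C)$ spin chain]{Nonramified solutions of Fuchsian equations and the spectrum of the closed $\mathrm{SL}(2,\C)$ spin chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the spectral problem for the closed Heisenberg chain with $N\ge3$ sites in arbitrary unitary principal series of the Lorentz group. This includes Lipatov's chain of reggeized gluons. For each value of the total spin, the transfer matrix has an orthonormal eigenbasis, and its spectrum is discrete and simple. The eigenvectors are in bijection with nonramified solutions of a pair of Fuchsian equations of order $N$. These solutions extend the hypergeometric functions of the complex field to equations with accessory parameters.
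\end{abstract}

\maketitle

\section{The statements}

\subsection{Introduction}
The hypergeometric functions of the complex field, studied by Neretin \cite{Ner}, are inverse Mellin transforms of products of gamma functions. Such a product obeys a two-term recurrence. Hence ${}_NG_N^\C(\zeta)$ is annihilated by an operator $\zeta^{-1}P_1(\theta)+P_2(\theta)$, where $\theta=\zeta\,\partial/\partial\zeta$, and by an antiholomorphic partner. The holomorphic solutions are ramified. Nevertheless, the pair of equations has a single-valued solution whenever the parameters of the two equations differ by integers.

Let us pass from two terms to three:
\begin{equation}\label{D}
D_\tau=\zeta^{-1}\Delta_+(\theta-\hf)-\tau(\theta)+\zeta\,\Delta_-(\theta+\hf),
\end{equation}
where
\[
\Delta_+(u)=\prod_{k=1}^N(u+a_k),\qquad \Delta_-(u)=\prod_{k=1}^N(u-b_k),\qquad \tau(u)=2u^N+\cdots.
\]
The singular points are $0,1,\infty$. The three leading coefficients of $\tau$ fix the exponents, and the other $N-2$ coefficients are accessory parameters. The existence of a single-valued solution is now a condition on $\tau$.

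Conditions of this kind come from physics. Lipatov \cite{Lip} and Faddeev and Korchemsky \cite{FK} identified the dynamics of $N$ reggeized gluons with a closed $\mathrm{SL}(2,\C)$ spin chain. Janik and Wosiek \cite{JW}, for $N=3$, and Derkachov, Korchemsky, Kota\'nski and Manashov \cite{DKM,DKKM}, for all $N$, derived quantization conditions for this chain and solved them numerically. To our knowledge, it has not been proved that the spectrum is discrete, that the eigenfunctions are complete, or that each solution of the conditions gives a state. Even the existence of a joint spectral decomposition is not automatic: commuting holomorphic and antiholomorphic operators need not commute in the sense of Nelson, see \cite{MN} and \cite[Section~3.3]{Ner}.

Here we prove all these assertions, together with the simplicity of the spectrum (Theorems~\ref{th1} and~\ref{th2}). Section~\ref{s2} contains the proofs. Special cases and earlier work are discussed in Section~\ref{s3}.

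\subsection{Notation}
As in \cite{Ner}, $\Lambda_\C$ is the set of pairs $a|a'$ of complex numbers with $a-a'\in\Z$. Its subgroup $\Lambda\simeq\Z\times\R$ is defined by $a'=-\ov a$. We denote a pair by the single letter $a$ and put
\[
[z]^a=z^a\ov z^{\,a'},\qquad \varrho(a)=\Re(a+a'),\qquad e=1|0 .
\]
Thus $|[z]^a|=|z|^{\varrho(a)}$. A number $c$ added to a pair means $c|c$. A pair substituted into a polynomial or a differential operator means its first component. A \emph{strip} is a subset of $\Lambda_\C$ on which $\varrho$ is bounded.

The gamma function of the complex field is $\GC(a)=\Gamma(a)/\Gamma(1-a')$. For $a\in\Lambda$ we have $|\GC(\hf+a)|=1$. On $\Lambda$ the function $\GC$ has no zeros, and its only pole is a simple pole at $0$. We use the beta integral
\begin{equation}\label{beta}
\int_\C[z]^{a-1}[1-z]^{b-1}\,dz=\pi\,\frac{\GC(a)\GC(b)}{\GC(a+b)} .
\end{equation}
Here $dz$ is the Lebesgue measure, and $dx$ will be a Haar measure on $\Lambda$. Brackets $\la\cdot,\cdot\ra$ denote the bilinear integral pairing. A superscript $t$ denotes the transpose, and $*$ the Hermitian adjoint. Finally, $\la z\ra=(1+|z|^2)^{1/2}$.

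\subsection{The chain}
Fix $N\ge3$ and $a_k,b_k\in\Lambda$, with indices taken modulo $N$. Put $r=N-2$. The Lax matrices and the transfer matrix are
\[
L_k(u)=\begin{pmatrix}u+\hf+a_k+z_k\partial_k&-\partial_k\\ z_k^2\partial_k+(1+a_k+b_k)z_k&u-\hf-b_k-z_k\partial_k\end{pmatrix},\qquad t(u)=\operatorname{tr}L_1(u)\cdots L_N(u).
\]
The $k$-th site carries the principal series representation of spin $(1+a_k+b_k)/2$, and $(a_k-b_k)/2$ is the inhomogeneity. Let $t'(u)$ be the same expression in $\ov z_k,\ov\partial_k,a'_k,b'_k$. The formal adjoint of $t(u)$ is $(-1)^Nt'(-\ov u)$. The coefficients of $t$ and $t'$ commute with each other and with the Lorentz group.

The total spin is fixed as follows. For $\sigma\in\Lambda$, let $\cH_\sigma$ be the space of functions on $\C^N$ such that
\[
\Psi(\lambda z_1+\mu,\dots,\lambda z_N+\mu)=[\lambda]^{\sigma-(N-1)/2}\,\Psi(z),\qquad \|\Psi\|^2:=\int_\Pi|\Psi|^2dz<\infty .
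\]
Here $\Pi=\{|z_1|\le1,\ 1\le\|z\|\le2\}$ and $\|z\|=\max|z_j-z_k|$. So $\cH_\sigma$ consists of the $L^2$-sections of a line bundle over $\mathbb P^{N-2}$. It is the usual model of the multiplicity space of a principal series representation in the tensor product of the $N$ sites.

Put $\wt\sigma=\sigma+\sum(a_k+b_k)$. The coefficient of $u^{N-2}$ in $t(u)$ is the total Casimir operator plus a constant. It follows that on $\cH_\sigma$ the three leading coefficients of $t(u)$ are scalars, namely those of
\[
\Delta_+(u+\hf)+\Delta_-(u-\hf)+\bigl(\sigma-\tfrac{N-1}2\bigr)\bigl(\wt\sigma+\tfrac{N-1}2\bigr)u^{N-2}.
\]
Let $\cT_\sigma\simeq\C^r$ be the set of all polynomials of degree $N$ with these three leading coefficients.

For $x\in\Lambda$, the \emph{Baxter operator} $T(x)\colon\cH_{\wt\sigma}\to\cH_\sigma$ is
\begin{equation}\label{K}
T(x)\Psi(z)=\int_{\C^N}K_x(z,w)\Psi(w)\,dw,\qquad K_x=\prod_{k=1}^N[z_k-w_k]^{-\frac12-a_k-x}[z_k-w_{k-1}]^{-\frac12-b_k+x}.
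\end{equation}

\subsection{The quantization condition}
Let $\tau\in\cT_\sigma$. Let $D_\tau^*$ be the formal adjoint of \eqref{D} with respect to $|\zeta|^{-2}d\zeta$; it is an antiholomorphic operator. We call a distribution $q$ on $\C^\times$ an \emph{admissible solution} for $\tau$ if
\begin{enumerate}
\item[(i)] $D_\tau q=D_\tau^*q=0$;
\item[(ii)] $q$ lies in the Sobolev space $H^s_{\rm loc}$ for every $s<r$;
\item[(iii)] $q=O(|\zeta|^{1-\eps})$ at $0$ and $q=O(|\zeta|^{-1+\eps})$ at $\infty$, for every $\eps>0$.
\end{enumerate}
For generic parameters this just means that $q$ is a single-valued solution on $\C\setminus\{0,1\}$, see Section~\ref{cases}. We define the Mellin transform $Q$ of $q$, and a function $\Phi_Q$ on $\Lambda^r$, by
\begin{equation}\label{Mellin}
q(\zeta)=\int_\Lambda Q(x)[\zeta]^x\,dx,\qquad \Phi_Q(x_1,\dots,x_r)=\det\bigl(x_j^{k-1}Q(x_j)\bigr)_{j,k=1}^r .
\end{equation}

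\subsection{The statements of the paper}
The parameters $a_k,b_k,\sigma\in\Lambda$ are arbitrary.

\begin{Theorem}\label{th1}
\begin{enumerate}
\item[(a)] The operators $T(x)$ are compact. There are orthonormal bases $\Psi_\nu$ of $\cH_\sigma$ and $\wt\Psi_\nu$ of $\cH_{\wt\sigma}$ such that $T(x)\wt\Psi_\nu=Q_\nu(x)\Psi_\nu$ for all $x\in\Lambda$.
\item[(b)] There are $\tau_\nu\in\cT_\sigma$ such that, in the sense of distributions,
\[
t(u)\Psi_\nu=\tau_\nu(u)\Psi_\nu,\qquad t(u)^*\Psi_\nu=\ov{\tau_\nu(u)}\,\Psi_\nu .
\]
Thus the coefficients of $t(u)$, defined on smooth sections, have strongly commuting normal extensions.
\item[(c)] The $\tau_\nu$ are pairwise distinct and have no accumulation point in $\cT_\sigma$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{th2}
\begin{enumerate}
\item[(a)] A nonzero admissible solution for $\tau\in\cT_\sigma$ exists if and only if $\tau$ is one of the $\tau_\nu$. It is unique up to a scalar, and its Mellin transform is proportional to $Q_\nu$.
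\item[(b)] The functions $\Phi_{Q_\nu}$ form an orthogonal basis of $\bigwedge^rL^2(\Lambda)$.
\end{enumerate}
\end{Theorem}

Apart from classical analysis, the proofs use two published results. They are the local Brascamp--Lieb inequality \cite{BCCT} and Manashov's unitarity theorem for the \emph{open} chain \cite{Man}. Both are stated below.

\section{Proofs}\label{s2}

\subsection{Compactness}
The function $\mathbf K=|K_x|=\prod|z_k-w_k|^{-1}|z_k-w_{k-1}|^{-1}$ does not depend on $x\in\Lambda$. We regard its $2N$ factors as the edges of a cycle.

\begin{Lemma}\label{bound}
There is $p<2$ with the following property. If $f,g\ge0$ are translation invariant and satisfy $f(\lambda z)=|\lambda|^{1-N}f(z)$, $g(\lambda w)=|\lambda|^{1-N}g(w)$, then
\[
\int_\Pi\int_{\C^N}\mathbf K(z,w)f(z)g(w)\,dw\,dz\le C\|f\|_{L^p(\Pi)}\|g\|_{L^p(\Pi)} .
\]
\end{Lemma}

\begin{proof}
The density $\mathbf Kfg\,dw\,dz$ is translation invariant, and dilations multiply it by $|\lambda|^2$. So, over any invariant subset, the conditions $z\in\Pi$ and $w\in\Pi$ give the same integral. By symmetry we may restrict to $z\in\Pi$, $\|w\|\le\|z\|$. For $|w_1|>10$ we have $\mathbf K\le C|w_1|^{-2N}$, and this part is at most $C\|f\|_{L^1(\Pi)}\|g\|_{L^1(\Pi)}$.

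The remaining region is bounded. Since $p<2$, the $L^p$-norm of $g$ on a bounded set is at most $C\|g\|_{L^p(\Pi)}$. Some $k$ satisfies $|z_k-z_{k+1}|\ge1/N$, so one of the two factors of $\mathbf K$ containing $w_k$ is bounded. Split the region accordingly and delete this factor. The other $2N-1$ edges form a path.

We now use \cite[Theorem~2.2]{BCCT}, in dual form. Let $\ell_j$ be linear surjections from a real space $\mathsf H$, and let $E_j\subset\mathsf H^*$ be the image of $\ell_j^t$. The integral of $\prod f_j\circ\ell_j$ over a ball is at most $C\prod\|f_j\|_p$, provided that
\[
\textstyle\sum_j\dim(Y\cap E_j)\le p\dim Y\qquad\text{for all subspaces }Y\subset\mathsf H^*.
\]
Apply this to $f$, $g$ and the $2N-1$ edge factors, which are locally in $L^p(\C)$.

The spaces $E_j$ belonging to $f$ and $g$ are complementary, so they contribute at most $\dim Y$. The spaces belonging to the edges of a path are independent, so they also contribute at most $\dim Y$. Suppose that $Y\neq0$ and both bounds are attained. Then $Y$ is spanned by forms $\Re c(z_i-w_j)$, so it vanishes on simultaneous translations. But together with $\Re c(z_i-w_j)$ it contains $\Re cz_i$, a contradiction. Hence the sum is at most $2\dim Y-1$, and $p=2-1/(4N)$ works.
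\end{proof}

Thus \eqref{K} converges absolutely for almost all $z$. The operator $T(x)$ is bounded, and its adjoint has the kernel $\ov{K_x}$. Moreover, $\mathbf K$ maps $L^2$ into $L^{p'}$, where $p'=p/(p-1)>2$.

On $\mathbb P^{N-2}\times\mathbb P^{N-2}$ the kernel of $T(x)$ is dominated by an integrable function. Cut the kernel at height $M$. The bounded part is a Hilbert--Schmidt operator. The remainder is uniformly bounded from $L^p$ to $L^{p'}$, and its norm from $L^\infty$ to $L^1$ tends to $0$ as $M\to\infty$. By the Riesz--Thorin theorem its norm on $L^2$ tends to $0$. So $T(x)$ is compact.

\subsection{The exchange relation}
For $a,b,x,y\in\Lambda$ consider the integral
\[
S(x,y)=\int_\C[z-v_+]^{-\frac12+a+x}[z-v_-]^{-\frac12+b-x}[z-w_+]^{-\frac12-a-y}[z-w_-]^{-\frac12-b+y}dz .
\]
It converges absolutely. With $\gamma_{a,b}(x)=\GC(\hf+a+x)/\GC(\hf-b+x)$ we have the known identity (cf.\ \cite{DKM})
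\begin{equation}\label{cross}
S(x,y)=\frac{\gamma_{a,b}(x)}{\gamma_{a,b}(y)}\,[v_+-w_+]^{x-y}[v_--w_-]^{y-x}\,S(y,x).
\end{equation}
To check it, note that both sides have the same M\"obius covariance. So we may take $(v_+,w_+,v_-,w_-)=(1,\infty,0,\lambda)$ and omit the factors containing $w_+$. By \eqref{beta}, for $0<\varrho(s)<1$ the integral $\int S(x,y)[\lambda]^{s-1}d\lambda$ equals
\[
\pi^2[-1]^{a+x}\,\GC(\hf+a+x)\GC(\hf-b+y)\,\frac{\GC(s)\GC(s+y-x)}{\GC(s+\hf-b+y)\GC(s+\hf+a+y)} .
\]
The fraction is unchanged under $(x,y,s)\mapsto(y,x,s+y-x)$, and this gives \eqref{cross}.

The kernels of $T(x)^*T(y)$ and $T(x)T(y)^*$ are products of $N$ such integrals. The powers in \eqref{cross} cancel around the cycle. With the unimodular function $\gamma=\prod\gamma_{a_k,b_k}=\prod\gamma_{a_k,b_{k+1}}$ we get
\[
T(x)^*T(y)=\frac{\gamma(x)}{\gamma(y)}T(y)^*T(x),\qquad T(x)T(y)^*=\frac{\gamma(y)}{\gamma(x)}T(y)T(x)^* .
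\]
Put $\widehat T=\gamma^{1/2}T$. Then the compact self-adjoint operators
$\left(\begin{smallmatrix}0&\widehat T(x)\\ \widehat T(x)^*&0\end{smallmatrix}\right)$
on $\cH_\sigma\oplus\cH_{\wt\sigma}$ commute. The operator $\operatorname{diag}(1,-1)$ changes the signs of their joint eigenvalues. From each pair of opposite nonzero joint eigenvalues choose one, and take an orthogonal basis of its eigenspace. This gives orthonormal systems $\Psi_\nu$ and $\wt\Psi_\nu$ with
\[
T(x)\wt\Psi_\nu=Q_\nu(x)\Psi_\nu,\qquad Q_\nu\not\equiv0 .
\]
The $\wt\Psi_\nu$ span the orthogonal complement of $\bigcap_x\ker T(x)$.

\subsection{The analytic continuation}
A \emph{test function} will be a product $\phi=\prod\phi_k(z_k)$ with $\phi_k\in C_c^\infty(\C)$. We have $K_x^t\phi(w)=\prod g_k(w_{k-1},w_k)$, where, omitting the index $k$,
\begin{gather*}
g(w',w)=\int\kappa_x(z)\phi(z)\,dz,\qquad \kappa_x=[z-w]^{-\alpha}[z-w']^{-\beta},\\
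\alpha=\hf+a+x,\qquad\beta=\hf+b-x .
\end{gather*}
The distribution $[z]^{-\alpha}$ is meromorphic in $\alpha\in\Lambda_\C$. Its poles are simple and lie at the points where $\alpha,\alpha'$ are positive integers \cite{GGV}. So for $w\ne w'$ the function $g$ is meromorphic in $x$.

\begin{Lemma}\label{cont}
For $\wt\Psi\in\cH_{\wt\sigma}$ the function $\la T(x)\wt\Psi,\phi\ra=\la\wt\Psi,K_x^t\phi\ra$ extends meromorphically to $\Lambda_\C$. Each index $k$ contributes at most simple poles, at the points where $\alpha_k$ or $\beta_k$ is a pair of positive integers. Away from the poles the function has polynomial growth in strips. On $\Lambda$ it is $O(\la x\ra^{1-N+\eps})$ for every $\eps>0$.
\end{Lemma}

\begin{proof}
Put $d=|w-w'|/(\la w\ra\la w'\ra)$. In a strip, away from the poles,
\begin{equation}\label{g}
|g|\le C\la x\ra^{M}d^{-\eps}\la w\ra^{-\varrho(\alpha)}\la w'\ra^{-\varrho(\beta)} .
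\end{equation}
Indeed, $[z]^{-\alpha}$ has bounded order in a strip. This gives \eqref{g} unless $w,w'$ are close to each other and to the support of $\phi$. In that case use a partition of unity at the scale $|w-w'|$. The two discs around $w$ and $w'$ give bounded contributions after rescaling, because $\varrho(\alpha+\beta)=2$. Outside them the integrand is $O(|z-w|^{-2})$, which gives a logarithm.

On $\Lambda$, taking absolute values gives \eqref{g} with $M=0$. Moreover,
\[
x(w'-w)\kappa_x=\bigl((z-w)(z-w')\partial_z+(\hf+a)(z-w')+(\hf+b)(z-w)\bigr)\kappa_x .
\]
So each integration by parts gains a factor $(|x|d)^{-1}$. Writing $d_k$ for $d(w_{k-1},w_k)$, we obtain, for every $M$,
\begin{equation}\label{Kphi}
|K_x^t\phi(w)|\le C\prod_k\la w_k\ra^{-2}d_k^{-\eps}(1+|x|d_k)^{-M},\qquad x\in\Lambda .
\end{equation}
In a strip, the same bound holds with the factors $(1+|x|d_k)^{-M}$ replaced by a power of $\la x\ra$.

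Put $\omega(w)=\min_k\la w_k\ra^{1+\eps}\cdot(\|w\|^\eps+\|w\|^{-\eps})$. Integrating first over translations and dilations, we see that $\|\wt\Psi/\omega\|_{L^2(\C^N)}\le C\|\wt\Psi\|$. Also
\[
\omega\le C\la w_1\ra^{1-\eps}d_2^{-\eps}\prod_{k\ge2}\la w_k\ra^{4\eps}.
\]
Hence $\omega K_x^t\phi\in L^2$, which proves the continuation and the polynomial growth. For $x\in\Lambda$, integrate $|\omega K_x^t\phi|^2$ successively over $w_N,\dots,w_2$, with the spherical measure $\la w\ra^{-4}dw$. By \eqref{Kphi} and H\"older's inequality, each step gives $\la x\ra^{-2+O(\eps)}$. The last integral $\int\la w_1\ra^{-2-2\eps}dw_1$ is finite.
\end{proof}

\begin{Lemma}\label{res}
Fix $j$. There is a unitary operator $U_j\colon\cH_{\wt\sigma}\to\cH_\sigma$ such that
\[
\frac{\la T(x)\wt\Psi,\phi\ra}{\prod_k\pi\GC(\hf-a_k-x)}\bigg|_{x=\frac12-a_j}=\la U_j\wt\Psi,\phi\ra .
\]
\end{Lemma}

\begin{proof}
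At this point $\alpha_k=1+a_k-a_j$ and $\beta_k=a_j+b_k\in\Lambda$. For $\alpha\in1+\Lambda$, the distribution $[z]^{-\alpha}/(\pi\GC(1-\alpha))$ is the kernel of a unimodular Fourier multiplier. For $\alpha=1$ it is $\delta(z)$. So the $j$-th factor of the kernel sets $z_j=w_j$, and this opens the cycle.

The operator is now a composition of the following steps. Multiply by $[z_j-w_{j-1}]^{-\beta_j}$, and apply the multiplier in the variable $w_{j-1}$, which becomes $z_{j-1}$. Then multiply by $[z_{j-1}-w_{j-2}]^{-\beta_{j-1}}$, and continue around the cycle. Each step is unitary between two of the spaces $\cH_\bullet$. To see this, fix two untransformed variables at $0$ and $1$, which identifies $\cH_\bullet$ with $L^2(\C^{N-2})$.

It remains to move the steps to $\phi$, one at a time. Each move is the Plancherel formula in one variable, the others being fixed. The integral over the other variables converges absolutely. Indeed, by \eqref{g} the intermediate functions are $O(\prod\la w_k\ra^{-2}d_k^{-\eps})$, and they have compact support in $w_j$. The $L^2$-norm of a vector of $\cH_\bullet$ in one variable is translation invariant and homogeneous of degree $2-N$ in the others, and it is square integrable on a shell. So the Cauchy--Schwarz inequality applies, as in Lemma~\ref{cont}.
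\end{proof}

If $T(x)\wt\Psi=0$ for all $x\in\Lambda$, then $U_j\wt\Psi=0$. So the $\wt\Psi_\nu$ form a basis. Choose $\phi$ with $\la\Psi_\nu,\phi\ra\ne0$. Then $Q_\nu(x)=\la T(x)\wt\Psi_\nu,\phi\ra/\la\Psi_\nu,\phi\ra$ has all the properties listed in Lemma~\ref{cont}. By Lemma~\ref{res}, $U_j\wt\Psi_\nu$ is a unimodular multiple of $\Psi_\nu$. So the $\Psi_\nu$ form a basis too, and Theorem~\ref{th1}(a) is proved. We have also obtained the following fact.

\begin{enumerate}
\item[$(\dagger)$] If a value $a$ occurs $m_a$ times among the $a_k$, then $Q_\nu$ has a pole of order exactly $m_a$ at $x=\hf-a$. The modulus of the leading coefficient does not depend on $\nu$.
\end{enumerate}

\subsection{The differential equations}
Put $M(w)=\left(\begin{smallmatrix}1&0\\w&1\end{smallmatrix}\right)$. Direct differentiation gives
\[
M(w')^{-1}L(x)M(w)\,\kappa_x=\begin{pmatrix}-\beta\,\kappa_{x-e}&*\\0&\alpha\,\kappa_{x+e}\end{pmatrix}.
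\]
By analytic continuation near $z=w$ and near $z=w'$, this holds for distributions in $z$. Multiply over the sites and take the trace:
\[
t(x)K_x=\Delta_+(x+\hf)K_{x+e}+\Delta_-(x-\hf)K_{x-e}.
\]
Pair this identity with $\phi$ and $\wt\Psi_\nu$. We get
\[
Q_\nu(x)\,t(x)\Psi_\nu=\bigl(\Delta_+(x+\hf)Q_\nu(x+e)+\Delta_-(x-\hf)Q_\nu(x-e)\bigr)\Psi_\nu .
\]
The function $Q_\nu$ is nonzero at infinitely many points of $\Lambda$, and $t$ is a polynomial. Hence $t(u)\Psi_\nu=\tau_\nu(u)\Psi_\nu$ for some $\tau_\nu\in\cT_\sigma$, and
\begin{equation}\label{Baxter}
\tau_\nu(x)Q_\nu(x)=\Delta_+(x+\hf)Q_\nu(x+e)+\Delta_-(x-\hf)Q_\nu(x-e).
\end{equation}

Define $q_\nu$ by \eqref{Mellin}. The function $Q_\nu$ is holomorphic for $|\varrho(x)|<1$. The factor $\Delta_+(x-\hf)$ cancels its poles on $\varrho=1$, and $\Delta_-(x+\hf)$ cancels those on $\varrho=-1$. So we may shift the contours, and \eqref{Baxter} becomes $D_{\tau_\nu}q_\nu=0$.

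The antiholomorphic argument gives $\wt\tau_\nu\in\cT_\sigma$ with
\[
t(u)^*\Psi_\nu=\ov{\wt\tau_\nu(u)}\,\Psi_\nu,\qquad D^*_{\wt\tau_\nu}q_\nu=0 .
\]
Here we use that, up to the sign $(-1)^N$, the adjoint of \eqref{D} has the same form in $\ov\zeta,\ov\theta,a',b'$. We show below that $\wt\tau_\nu=\tau_\nu$.

The bound $Q_\nu=O(\la x\ra^{1-N+\eps})$ gives condition (ii). Shifting the contour inside $|\varrho|<1$ shows that $|\zeta|^{\pm(1-\eps)}q_\nu$ lie in a Sobolev space of negative order on the cylinder $\C^\times$. The operator $\zeta D_\tau$ is uniformly elliptic near $0$, and so is $\zeta^{-1}D_\tau$ near $\infty$. This gives (iii). For the same reason, (iii) for a solution implies the same bounds for all $\theta^j\ov\theta^kq$.

\begin{Lemma}\label{wr}
Let $\Omega_\nu=\det(\theta^j\ov\theta^kq_\nu)_{j,k=0}^{N-1}$. For $\zeta\ne0,1$, the number $|\Omega_\nu(\zeta)|$ is nonzero and does not depend on $\nu$.
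\end{Lemma}

\begin{proof}
Locally, $q_\nu$ is a bilinear combination of holomorphic and antiholomorphic solutions of the two equations. So $\Omega_\nu$ is a constant times a product of two Wronskians. Up to constants, these depend only on the two leading coefficients of the equations, which do not involve $\nu$. It remains to compare the asymptotics at $0$.

There $q_\nu$ has a convergent Frobenius expansion, whose terms correspond to the poles of $Q_\nu$. By $(\dagger)$,
\[
q_\nu=\sum_a[\zeta]^{\frac12-a}P_a(\log|\zeta|)+O(|\zeta|^{2-\eps}).
\]
Here $\deg P_a=m_a-1$, and the modulus of the leading coefficient of $P_a$ does not depend on $\nu$. The expansion can be differentiated.

The functions $\zeta^{1/2-a}\log^i\zeta$ with $i<m_a$ form a basis of $\ker\Delta_+(\theta-\hf)$. In this basis and its antiholomorphic counterpart, the sum over $a$ has a block diagonal matrix. Each block is antitriangular, and its antidiagonal entries are fixed nonzero multiples of the leading coefficient of $P_a$. Hence $|\Omega_\nu|\sim c|\zeta|^N$, where $c\neq0$ does not depend on $\nu$.
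\end{proof}

\subsection{Orthogonality and uniqueness}
Put $\xi=\zeta-1$. For $\tau\in\cT_\sigma$, the coefficient of $\theta^N$ in \eqref{D} is $\xi^2/\zeta$, and the coefficient of $\theta^{N-1}$ vanishes at $\xi=0$. So near $\xi=0$ both $D_\tau$ and $D_\tau^t$ have the form
\[
D=\partial^Nc_0\xi^2+\partial^{N-1}c_1\xi+(\text{an operator of order }r),\qquad c_0(0)\ne0 .
\]
Let $X^s$ be the space of germs $v$ at $\xi=0$ with $\xi^jv\in H^{s+j}$ for $j=0,1,2$. Then $D$ maps $X^s$ to $H^{s-r}$. Mollification converges in $X^s$. Therefore, for $v$ and $w$ supported near $\xi=0$,
\begin{equation}\label{parts}
\la Dv,w\ra=\la v,D^tw\ra\qquad\text{if }v\in X^s,\ w\in X^{s'},\ s+s'\ge r .
\end{equation}

\begin{Lemma}\label{reg}
If $Dv=0$ and $v\in H^s$ near $\xi=0$, then $v\in X^{s'}$ for all $s'<s$.
\end{Lemma}

\begin{proof}
Suppose $\xi v\in H^{s+\eta}$ with $0\le\eta\le1$. Since $\partial^N$ is elliptic, the equation gives $\xi^2v\in H^{s+\eta+1}$. Cut $v$ off and take the Fourier transform $\widehat v$. Multiplication by $\xi$ becomes an elliptic operator $\mathsf d$ of order one. On a dyadic annulus of radius $\rho$, with the norms on the right taken on a larger annulus,
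\[
\|\mathsf d\widehat v\|\le C\bigl(\lambda\|\mathsf d^2\widehat v\|+\lambda^{-1}\|\widehat v\|\bigr),\qquad 0<\lambda\le\rho .
\]
Taking $\lambda=\rho^{(1+\eta)/2}$, we get $\xi v\in H^{s+(1+\eta)/2}$. Start from $\eta=0$ and iterate.
\end{proof}

\begin{Lemma}\label{green}
Let $\tau,\tau_1\in\cT_\sigma$. Let $q,q_1$ satisfy {\rm(ii)}, {\rm(iii)} and $D_\tau q=D^*_{\tau_1}q_1=0$. Then
\begin{equation}\label{orth}
\int_\Lambda(\tau-\tau_1)(x)\,Q(x)\,\ov{x^kQ_1(x)}\,dx=0,\qquad 0\le k<r .
\end{equation}
\end{Lemma}

\begin{proof}
Put $w=\ov\theta^k\ov q_1$. Then $D^t_{\tau_1}w=0$. By Lemma~\ref{reg}, $q\in X^s$ and $w\in X^{s-k}$ for all $s<r$. So \eqref{parts} applies at $\zeta=1$. A cutoff at $|\zeta|=\delta$ or at $|\zeta|=1/\delta$ produces an error $O(\delta^{-1}\delta^{2-2\eps})$. Hence $\la D_{\tau_1}q,w\ra=0$. Now $D_{\tau_1}q=(\tau-\tau_1)(\theta)q$, and $\deg(\tau-\tau_1)<r$. Both this function and $w$ lie in $L^2$ of the cylinder, and the Plancherel formula gives \eqref{orth}.
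\end{proof}

Take $q=q_1=q_\nu$. Then \eqref{orth} gives $\int|(\tau_\nu-\wt\tau_\nu)Q_\nu|^2dx=0$. So $\wt\tau_\nu=\tau_\nu$, and $q_\nu$ is admissible.

In general, the inner product of $\Phi_Q$ and $\Phi_{Q_1}$ equals
\[
r!\,\det\Bigl(\int_\Lambda x^jQ\,\ov{x^kQ_1}\,dx\Bigr)_{j,k=0}^{r-1}.
\]
If $\tau\neq\tau_1$, then \eqref{orth} is a nontrivial linear relation among the rows. Hence
\begin{equation}\label{perp}
\Phi_Q\perp\Phi_{Q_1}\quad\text{for admissible solutions with }\tau\ne\tau_1 .
\end{equation}

\begin{Lemma}\label{uniq}
Every admissible solution $q$ for $\tau_\nu$ is a multiple of $q_\nu$.
\end{Lemma}

\begin{proof}
Let $D=D_{\tau_\nu}$, and let $J$ be the Lagrange concomitant, so that $\theta J(v,w)=wDv-vD^tw$. For $\zeta\ne0,1$ it is a nondegenerate bilinear form in the vectors $(\theta^jv)_{j<N}$ and $(\theta^jw)_{j<N}$. Its coefficients are combinations of $\zeta^{-1},1,\zeta$. Put
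\[
J_k=J(q,\ov\theta^k\ov q_\nu),\qquad 0\le k\le N-1=r+1 .
\]
These functions are antiholomorphic on $\C\setminus\{0,1\}$. By (iii) they tend to $0$ at $0$ and at $\infty$.

Put $l_k=\max(0,k-r+1)$, so that $l_k\le2$. We claim that $J_k$ has at most a pole of order $l_k$ at $1$. The function $w=\ov\xi^{\,l}\,\ov\theta^k\ov q_\nu$ satisfies $D^tw=0$. The antiholomorphic version of Lemma~\ref{reg} gives $w\in H^{s-k+l_k}$ for $l\ge l_k$ and $s<r$. Lemma~\ref{reg} then gives $w\in X^{s-k+l_k}$ for all $s<r$. Apply \eqref{parts} to $w$ and to $q$ multiplied by a cutoff function. By Stokes' formula, the integral of $\ov\xi^{\,l}J_k\,d\ov\zeta/\ov\zeta$ over a small circle around $1$ vanishes for all $l\ge l_k$. This proves the claim.

It follows that $J_k=0$ for $k\le r$, and that $J_{r+1}=c(q)\,\ov\zeta/(\ov\zeta-1)^2$, where $c$ is a linear functional. Suppose $c(q)=0$. By Lemma~\ref{wr}, the vectors $(\theta^j\ov\theta^k\ov q_\nu)_{j<N}$, $k<N$, span $\C^N$. Since $J$ is nondegenerate, $q=0$. So the space of admissible solutions is one-dimensional.
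\end{proof}

\subsection{Separation of variables}
Let $c=(c_1,\dots,c_{2n-2})\in\Lambda^{2n-2}$ and $c^\flat=(-c_2,\dots,-c_{2n-3})$. For a function $F$ on $\C^n$ put
\[
R(x)F(v)=\int_{\C^n}\prod_{k=1}^{n-1}[z_k-v_k]^{-\frac12+c_{2k-1}+x}[z_{k+1}-v_k]^{-\frac12+c_{2k}-x}F(z)\,dz .
\]
If $F\in C_c^\infty$, then $R(x)F\in L^2(\C^{n-1})$ by \eqref{g}. Let $\cS_1F(p)=\int F(z)\exp(\ov p\,\ov z-pz)\,dz$, and define recursively
\[
\cS_nF(p;x_1,\dots,x_{n-1})=p\prod_{k\ge2}(x_1-x_k)\cdot\cS_{n-1}\bigl(R(x_1)F\bigr)(p;x_2,\dots,x_{n-1}).
\]
Here $\cS_{n-1}$ has the parameters $c^\flat$. Let $B_n(u)$ be the upper right entry of $L_1(u)\cdots L_n(u)$, for $c=(a_1,b_2,a_2,\dots,a_{n-1},b_n)$. It has degree $n-1$ in $u$ and commutes with translations.

\begin{Theorem}[Manashov \cite{Man}; the eigenfunctions are from \cite{DKM}]\label{sov}
There are a constant $C_n$ and unimodular functions $\varpi_k$ on $\Lambda$ such that $C_n\prod\varpi_k(x_k)\,\cS_n$ extends to a unitary operator
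\[
L^2(\C^n)\to L^2(\C)\otimes\textstyle\bigwedge^{n-1}L^2(\Lambda).
\]
It turns translations into multiplication by characters in $p$. On $C_c^\infty$, it turns $B_n(u)$ and $B_n(u)^*$ into multiplication by $-p\prod(u-x_k)$ and by the conjugate function.
\end{Theorem}

In \cite{Man} this is written with $|p|$ in place of $p$, and for symmetric functions with the weight $\prod_{j<k}|x_j-x_k|^2$.

From now on $n=N-1$ and $c=(a_1,b_2,\dots,b_n)$. We write $\cS$ for the unitary operator of Theorem~\ref{sov}. The next task is to compute $\cS$ on the eigenvectors.

\medskip\noindent\textbf{(1).} We send the last site to infinity. For $\Psi\in\cH_\sigma$ put
\[
\check\Psi(z_1,\dots,z_n)=\prod_{k\le n}[z_k]^{-1-a_k-b_k}\,\Psi(1/z_1,\dots,1/z_n,0).
\]
Up to a constant, this is a unitary map onto a space of homogeneous functions on $\C^n$ whose degree has $\varrho=-n$. For $f=\partial f_1$ with $f_1\in C_c^\infty(\C)$, put
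\[
\Psi^f(z)=\int\check\Psi(z_1-\mu,\dots,z_n-\mu)f(\mu)\,d\mu .
\]
By Bochner's formula for spherical harmonics \cite[Chapter~IV]{SW}, the Fourier transform is unitary, up to a constant, on homogeneous functions of such degree. Convolution with $f$ becomes multiplication by $\widehat f(p)$, where $p=p_1+\dots+p_n$. Take $p$ and the ratios $p_k/p$ as coordinates. We see that, up to a constant, $\Psi\otimes\widehat f\mapsto\Psi^f$ extends to a unitary operator
\begin{equation}\label{tensor}
\cH_\sigma\otimes L^2(\C,|p|^{-2}dp)\to L^2(\C^n).
\end{equation}
Translations act on the second factor by characters.

\medskip\noindent\textbf{(2).} Let $\Psi=\Psi_\nu$ and $Q=Q_\nu$. Invert all variables in \eqref{K}. This gives
\[
Q(y)\check\Psi(z)=\int_{\C^{n+1}}\prod_{k=1}^n[z_k-w_k]^{-\frac12-a_k-y}[z_k-w_{k-1}]^{-\frac12-b_k+y}\,\Theta(w_0,\dots,w_n)\,dw ,
\]
where $\Theta$ does not depend on $y$. Let $H(z)$ be the integral of the absolute value. It is homogeneous of degree $-n$. Since $\mathbf K|\wt\Psi_\nu|\in L^{p'}(\Pi)$, H\"older's inequality gives, for small $\eta>0$,
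\begin{equation}\label{H}
\bigl(\min|z_k|\bigr)^{-\eta}H\in L^2(\{1\le|z|\le2\}).
\end{equation}

Call $\psi\in C_c^\infty(\C^{n-1})$ \emph{exact} if $\psi=\sum_k\partial_k\psi_1$ with $\psi_1\in C_c^\infty$. For exact $\psi$, locally uniformly in $x$,
\[
|R(x)^t\psi|\le \frac{C\,m(z)}{\min\la z_k\ra},\qquad m=\frac{\prod_{k<n}\bigl(1+\log^+|z_k-z_{k+1}|^{-1}\bigr)}{\la z_1\ra\la z_2\ra^2\cdots\la z_{n-1}\ra^2\la z_n\ra}.
\]
The bound $Cm$ follows by taking absolute values. If all $z_k$ are far from the support, one integration by parts gives the extra factor. The $L^2$-norm of $m$ on the shell $|z|\asymp\rho$ grows at most like a power of $\log\rho$. By \eqref{H}, this shell contributes $O(\rho^{-\eta/2})$ to $\int H|R(x)^t\psi|$. Near the origin, $H\in L^s$ for $s<2$ and $m\in L^s$ for $s<\infty$. Thus
\begin{equation}\label{conv}
\int_{\C^n}H\,|R(x)^t\psi|\,dz<\infty .
\end{equation}

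Substitute the formula for $Q(y)\check\Psi$ into $\la\check\Psi,R(x)^t\psi\ra$. By \eqref{conv} we may integrate over $z$ first. We get a product of $n$ integrals $S(x,y)$, of which the first has $v_-=\infty$ and the last has $v_+=\infty$. Apply \eqref{cross} to each of them. The powers cancel along the chain. With $\gamma_0=\prod_{k\le n}\gamma_{a_k,b_k}$ we obtain
\[
\gamma_0(y)Q(y)\,\la\check\Psi,R(x)^t\psi\ra=\gamma_0(x)Q(x)\,\la\check\Psi,R(y)^t\psi\ra .
\]
Fix $y$ with $Q(y)\ne0$. Then there is a linear functional $\Xi$ on exact functions such that
\begin{equation}\label{fact}
\la\check\Psi,R(x)^t\psi\ra=\gamma_0(x)Q(x)\,\Xi(\psi).
\end{equation}

\medskip\noindent\textbf{(3).} For $F\in C_c^\infty(\C^n)$ put $VF(x)=-B_{n-1}(x)R(x)F$, where $B_{n-1}$ has the parameters $c^\flat$. By Theorem~\ref{sov},
\[
\cS_nF(p;x,\cdot)=\cS_{n-1}\bigl(VF(x)\bigr)(p;\cdot).
\]
So $V$ extends to a bounded operator from $L^2(\C^n)$ to $L^2(\Lambda\times\C^{n-1})$. By continuity, for compactly supported $F\in L^2$ and $\psi\in C_c^\infty(\C^{n-1})$ we have
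\[
\la VF(x),\psi\ra=-\la F,R(x)^tB_{n-1}(x)^t\psi\ra\quad\text{for almost all }x .
\]

Apply this to $F_\rho=(\chi(z/\rho)\check\Psi)*f$, where $\chi$ is a cutoff function and the convolution is along the diagonal. We have $F_\rho\to\Psi^f$ in $L^2$, because interchanging the cutoff and the convolution costs $O(1/\rho)$. Move the convolution to $\psi$. It then becomes an exact function $\psi_f$, and $B_{n-1}(x)^t\psi_f$ is exact too. So \eqref{conv} allows us to let $\rho\to\infty$, and \eqref{fact} gives
\[
\la V\Psi^f(x),\psi\ra=-\gamma_0(x)Q(x)\,\Xi\bigl(B_{n-1}(x)^t\psi_f\bigr).
\]
The last factor is a polynomial in $x$ of degree at most $n-2=r-1$.

Consequently, as a function of $x_1$, $\cS\Psi^f$ lies in the $r$-dimensional space spanned by $\varpi\,x^kQ$, $k<r$. Here $\varpi=\varpi_1\gamma_0$ is unimodular and does not depend on $\nu$. By antisymmetry, $\cS\Psi^f$ takes values in the $r$-th exterior power of this space, which is a line. Thus
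\begin{equation}\label{sep}
\cS\Psi_\nu^f\in L^2(\C)\otimes\Bigl(\Phi_{Q_\nu}\prod_k\varpi(x_k)\Bigr).
\end{equation}

\subsection{The end of the proofs}
By \eqref{tensor}, the $\Psi_\nu^f$ span $L^2(\C^n)$. By \eqref{sep} and Theorem~\ref{sov}, the $\Phi_{Q_\nu}$ span $\bigwedge^rL^2(\Lambda)$.

Suppose that $\tau_\mu=\tau_\nu$ with $\mu\ne\nu$. By Lemma~\ref{uniq}, $Q_\mu$ is proportional to $Q_\nu$. So \eqref{sep} places the closed spans of the $\cS\Psi_\mu^f$ and of the $\cS\Psi_\nu^f$ in the same copy of $L^2(\C)$. They are orthogonal and invariant under multiplication by characters. Hence they consist of the functions supported on two disjoint sets. But by \eqref{tensor} each of these sets has full measure. This contradiction shows that the $\tau_\nu$ are distinct. Together with \eqref{perp}, it proves Theorem~\ref{th2}(b).

Let $q\ne0$ be admissible for $\tau$. The functions $x^kQ$, $k<r$, are linearly independent in $L^2(\Lambda)$, so $\Phi_Q\ne0$. By completeness, $\Phi_Q$ is not orthogonal to some $\Phi_{Q_\nu}$. Then $\tau=\tau_\nu$ by \eqref{perp}, and $q$ is a multiple of $q_\nu$ by Lemma~\ref{uniq}. This proves Theorem~\ref{th2}(a).

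The eigenvalue equations in Theorem~\ref{th1}(b) were proved above. They show that the $\nu$-th coefficient of $t(u)\Psi$, for a smooth section $\Psi$, is $\tau_\nu(u)$ times that of $\Psi$. So the corresponding diagonal operators extend the coefficients of $t(u)$.

Finally, suppose that an infinite subsequence of the $\tau_\nu$ is bounded. The $Q_\nu$ are uniformly bounded on $\Lambda$ by Lemma~\ref{bound}, and they tend to $0$ pointwise because $T(x)$ is compact. So $q_\nu\to0$ in $H^{-2}$. Along the subsequence the elliptic estimates are uniform, so $q_\nu\to0$ with all derivatives, locally on $\C\setminus\{0,1\}$. This contradicts Lemma~\ref{wr}, and Theorem~\ref{th1}(c) follows.\qed

\section{Additions}\label{s3}

\subsection{Some special cases}\label{cases}

\subsubsection{Generic parameters}
The operator $D_\tau$ has the local solutions $\zeta^{1/2-a_k}(1+\cdots)$ at $0$ and $\zeta^{b_k-1/2}(1+\cdots)$ at $\infty$, provided there are no resonances. Its exponents at $1$ are
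\[
0,1,\dots,r-1,\qquad \tfrac{r-1}2-\sigma,\qquad \tfrac{r-1}2+\wt\sigma .
\]
Assume that the numbers $\Im a_k$ are distinct, that the numbers $\Im b_k$ are distinct, and that $\Im\sigma$, $\Im\wt\sigma$, $\Im(\sigma+\wt\sigma)$ are nonzero. Then a single-valued solution of both equations on $\C\setminus\{0,1\}$ can only pair each exponent with its primed partner, or an integer with an integer. Such a solution is automatically admissible. So in this case \emph{the spectrum is exactly the set of accessory parameters for which the two equations have a common nonramified solution}.

\subsubsection{Three sites}
For $N=3$ the operators $D_\tau$ differ from each other by constants, and $\Phi_Q=Q$. By Theorem~\ref{th2}, the admissible eigenfunctions of the third order operator $D_\tau$ form an orthogonal basis of $L^2(\C^\times,|\zeta|^{-2}d\zeta)$.

\subsubsection{Lipatov's chain}
The chain of reggeized gluons has the spins $0|1$, which corresponds to $a_k=b_k=-\hf\big|\hf$. Here all exponents at $0$ coincide, and so do all exponents at $\infty$. The theorems cover this case for every total spin in the principal series. In \cite{DKM} the energy of a state is expressed through its Baxter function. Theorem~\ref{th2} gives the complete list of these functions.

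\subsection{References, links and problems}

\noindent\textbf{(1).} The kernel \eqref{K}, the Baxter equation and the separated representation for this chain are due to Derkachov, Korchemsky and Manashov \cite{DKM}. The triangularity argument behind \eqref{Baxter} goes back to Pasquier and Gaudin \cite{PG}. The passage to Fuchsian equations appears in \cite{JW,DKKM}; a different approach to the quantization conditions was proposed by de Vega and Lipatov \cite{dVL}. Orthogonality by means of a determinant of moments, as in \eqref{perp}, is the device of functional separation of variables \cite{CGL}. The new points here are the compactness, the completeness, the simplicity of the spectrum, and the sufficiency of the quantization condition.

\medskip\noindent\textbf{(2).} The closest rigorous results known to us concern other models. For the open chain there is Theorem~\ref{sov}. For the periodic Toda chain, completeness was proved by An \cite{An}. The idea of controlling holomorphic and antiholomorphic Hamiltonians by compact commuting integral operators is taken from Etingof, Frenkel and Kazhdan \cite{EFK}. They use it for the Gaudin model, whose spectrum is described by equations of second order. For related one-variable problems with continuous spectrum, see \cite{MN,BSS}.

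\medskip\noindent\textbf{(3).} We do not treat sites in the complementary series, and we do not determine the lowest energy. A chain with the symmetry $\mathrm{SL}(m,\C)$ leads to an operator like \eqref{D} with $m+1$ terms. It is natural to expect that both theorems extend to that case.

\end{document}
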